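\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,chngcntr}
\usepackage{hyperref}

\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcounter{intro}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{intro-theorem}[intro]{Theorem}
\newtheorem{intro-corollary}[intro]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\D}{\mathscr{D}}
\newcommand{\shO}{\mathscr{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\AAA}{\mathbf{A}}
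\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title{Uniform finite determinacy for Hodge ideals and $V$-filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a reduced divisor on a smooth complex $n$-dimensional variety, and let $\m$ be the ideal of a point. We prove that the Hodge ideal $I_k(D)$ is determined modulo $\m^r$ by a jet of $D$ whose order depends only on $n$, $k$ and $r$. The singularities of $D$ are arbitrary. We deduce this from a similar theorem for the Hodge-filtered $V$-filtration of any mixed Hodge module along any tuple of functions.
\end{abstract}

\maketitle

\section{Introduction}

A non-isolated hypersurface singularity is not determined by any of its jets, and for isolated singularities in a given dimension the order of determinacy is unbounded. We show that Hodge ideals are nevertheless finitely determined, with an order that does not depend on the singularity:

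\begin{intro-theorem}\label{thmA}
For all $n\geq 1$, $k\geq 0$ and $r\geq 1$, there is an integer $q=q(n,k,r)$ with the following property. If $X$ is a smooth complex variety of dimension $n$, if $\m$ is the ideal of a point of $X$, and if $D$ and $E$ are reduced effective divisors such that $\shO_X(-D)+\m^q=\shO_X(-E)+\m^q$, then
$$I_k(D)+\m^r=I_k(E)+\m^r.$$
\end{intro-theorem}

Here $I_k(D)$ is the ideal introduced in \cite{MP1}, given in terms of Saito's Hodge filtration by $F_k\shO_X(*D)=I_k(D)\otimes\shO_X\big((k+1)D\big)$.

The problem goes back to Musta\c{t}\u{a}, Olano and Popa, who wanted to reduce questions about Hodge ideals to the case of isolated singularities. They conjectured in \cite[Conjecture~11.1]{MOP} that $I_k(E)\subseteq I_k(D)+\m^r$ whenever $\shO_X(-E)\subseteq\shO_X(-D)+\m^q$, for some $q$ depending on $D$. This was recently proved by Zheng and Zuo \cite{ZZ}. Theorem~\ref{thmA} gives the opposite inclusion as well, and removes the dependence on $D$; see also Remark~\ref{rmk_MOP}. Both improvements are substantial already for $k=0$ and $r=1$. In that case the conjectured inclusion follows from the summation formula for multiplier ideals. Theorem~\ref{thmA}, on the other hand, says that log canonicity can be read off from a jet of bounded order. This is a consequence of the $\m$-adic semicontinuity and the ascending chain condition for log canonical thresholds, proved by Koll\'ar \cite{Kollar} and de~Fernex--Ein--Musta\c{t}\u{a} \cite{dFEM}.

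Theorem~\ref{thmA} is a special case of a result about arbitrary mixed Hodge modules. Let $(M,F)$ be the filtered left $\D_X$-module underlying a mixed Hodge module, indexed so that $F_{-1}M=0$. For a tuple of functions $f=(f_1,\ldots,f_c)$, let $M_f$ be the direct image of $M$ by the graph embedding $X\to X\times\AAA^c$. As a filtered $\shO_X$-module, it does not depend on $f$:
$$M_f=\bigoplus_{a\in\ZZ_{\geq0}^c}M\,\partial_t^a,\qquad F_kM_f=\Lambda_k:=\bigoplus_aF_{k-|a|}M\,\partial_t^a.$$
The singularities of $f$ are recorded by the Kashiwara--Malgrange filtration $V^\bullet M_f$ along $t=0$, and thus by the submodules $F_kV^\beta M_f\subseteq\Lambda_k$.

\begin{intro-theorem}\label{thmB}
Fix $(M,F)$, a point $x\in X$ with ideal $\m$, integers $c,r\geq1$ and $k\geq0$, and a real number $\beta$. There is an integer $q\geq 1$ such that for all $f,g\in\shO_{X,x}^{\oplus c}$ with $f\equiv g \bmod \m^q$, and all $\gamma\in[\beta-\frac1q,\beta]$, we have
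$$F_kV^{\gamma}M_f+\m^r\Lambda_k=F_kV^{\beta}M_g+\m^r\Lambda_k.$$
If $M=\shO_X$, then $q$ depends only on $\dim X$, $c$, $k$, $r$ and $\beta$.
\end{intro-theorem}

One may take for $M$ the intersection cohomology module of a subvariety of $X$, so the theorem also applies to functions on singular varieties. We record two consequences of the case $M=\shO_X$. The first uses tuples of functions.

\begin{intro-corollary}\label{corC}
For all $n$ and $k$, there is $q$ with the following property. Let $Z$ and $Z'$ be reduced subschemes of a smooth $n$-dimensional variety, defined at a point $x$ by regular sequences that are congruent modulo $\m^q$. Then $Z$ is $k$-Du Bois at $x$ if and only if $Z'$ is.
\end{intro-corollary}

The second comes from the freedom in the choice of $\gamma$. For minimal exponents, the question was raised in \cite{MP3}.

\begin{intro-corollary}\label{corD}
Fix $n$ and $i$. The set of $i^{\rm th}$ smallest spectral numbers (counted with multiplicity) of isolated hypersurface singularities in $n$ variables satisfies the ascending chain condition. So does the set of minimal exponents of arbitrary hypersurface singularities in $n$ variables.
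\end{intro-corollary}

The proof of Theorem~\ref{thmB} uses an auxiliary filtration $V_N$ on $M_f$, in which the coordinates on $X$ have weight $1$ and those on $\AAA^c$ have weight $N$. It depends only on the $N$-jet of $f$, and its associated graded is again a mixed Hodge module. We show that $V_N$ computes $F_kV^\beta M_f$ modulo $\m^r$, provided that the $V$-filtration of this graded module has no jumps just below $\beta$. This step combines a lifting theorem for nearby cycles with a result of Chen--Dirks \cite{CD}. We then show that such a gap exists for some bounded $N$. An approximate Bernstein--Sato equation bounds the number of monodromy eigenvalues, and the rational structure turns this into a bound on their orders. Finally, a compactness argument on the space of formal power series bounds the size of the equation. This last step plays the role of the generic limits in \cite{dFM}, \cite{Kollar}, \cite{dFEM}. It gives no explicit value for the uniform constant $q$; for an explicit bound when $D$ is fixed, see Remark~\ref{rmk_explicit}.

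\section{Specialization of the Hodge and $V$-filtrations}

The aim of this section is Proposition~\ref{comparison}, which compares the $V$-filtration with a weighted version of it.

\subsection{Preliminaries}
We work with algebraic left $\D$-modules on smooth affine varieties, and identify them with their global sections. By a \emph{Hodge module} we mean a filtered $\D$-module $(\M,F)$ with $F_{-1}\M=0$ which, up to a shift of $F$, underlies a mixed Hodge module with rational coefficients \cite{Saito-MHM}.

Let $Z\subset Y$ be defined by part $y_1,\ldots,y_e$ of a system of algebraic coordinates, and put $\theta=\sum_{i\leq e}\partial_{y_i}y_i$. The $V$-filtration of $\M$ along $Z$ is decreasing, exhaustive, discrete and left continuous, with rational jumps. We index it by $\RR$, so that $\theta-\lambda$ is nilpotent on $\gr_V^\lambda\M$. It depends only on $Z$, and it commutes with smooth pull-back. It has the following description (see for instance \cite{BMS}):
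\begin{equation}\label{criterion}
u\in V^\lambda\M\iff b(\theta)u\in V^1\D_Y\cdot u\ \text{ for some $b\neq0$ with roots in $[\lambda,\infty)$.}
\end{equation}

When $Z$ is a divisor, we use the following facts from \cite[\S3.2]{Saito-MHP} and \cite[\S2]{Saito-MHM}. If $\iota$ is the inclusion of $Y\smallsetminus Z$, then for $\lambda>0$ the module $V^\lambda\M$ depends only on $\iota^*\M$, and
\begin{equation}\label{open_part}
F_kV^\lambda\M=V^\lambda\M\cap\iota_*\iota^*F_k\M.
\end{equation}
The nearby cycles $\psi\M=\bigoplus_{0<\lambda\leq1}\gr_V^\lambda\M$, with the filtration induced by $F$, form a Hodge module on $Z$. Their monodromy is an automorphism of the underlying rational perverse sheaf, and it has the single eigenvalue $\exp(-2\pi\sqrt{-1}\lambda)$ on $\gr_V^\lambda\M$.

In arbitrary codimension we need the following.

\begin{lemma}\label{CD}
If $\M$ is a Hodge module and $V$ is its $V$-filtration along $Z$, then for every $k$ we have:
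\begin{enumerate}
\item[i)] $F_kV^\lambda\M=\sum_{i\leq e}y_i\cdot F_kV^{\lambda-1}\M$ for $\lambda>e$.
\item[ii)] $F_k\M\subseteq V^{-k}\M$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Theorem~1.1]{CD}, the Koszul complex $V^\alpha\M\to\cdots\to V^{\alpha+e}\M$ of the $y_i$ is filtered acyclic for $\alpha>0$, and the Koszul complex $\gr_V^{\alpha+e}\M\to\cdots\to\gr_V^\alpha\M$ of the $\partial_{y_i}$ is filtered acyclic for $\alpha<0$. The first statement gives i). The second gives $F_k\gr_V^\alpha\M=\sum_i\partial_{y_i}F_{k-1}\gr_V^{\alpha+1}\M$ for $\alpha<0$. By induction on $k$ we get $F_k\gr_V^\alpha\M=0$ for $\alpha<-k$, which is ii).
\end{proof}

\subsection{Weighted $V$-filtrations}\label{weighted}
We recall the weighted form of Verdier specialization; compare \cite{BMS} and \cite{CDO}. Let $y_1,\ldots,y_m$ be algebraic coordinates on $Y$, and give $y_i$ the weight $w_i\in\ZZ_{\geq0}$. Let $I_w^j$ be the ideal generated by the monomials of weight at least $j$, and put
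$$V_w^j\D_Y=\sum_aI_w^{\,j+w\cdot a}\,\partial_y^a,\qquad\theta_w=\sum_iw_i\,\partial_{y_i}y_i.$$

The variety $Y_w=\operatorname{Spec}\bigoplus_{j\in\ZZ}I_w^jz^{-j}$ is smooth, with coordinates $z$ and $\tilde y_i=y_i/z^{w_i}$. Its open subset $(z\neq0)$ is $Y\times\mathbf{G}_m$. Let $\iota$ be the inclusion of this subset and $p$ its projection to $Y$. For a Hodge module $\M$ on $Y$, consider the Hodge module
$$\M_w=\iota_*p^*\M=\M[z,z^{-1}].$$
It has no $z$-torsion, so $F_k\M_w\subseteq(F_k\M)[z,z^{-1}]$. For $u\in\M$, we write $u[i]=uz^{i+|w|-1}$. This normalization gives
\begin{equation}\label{euler}
\partial_zz\cdot u[i]=\big((\theta_w+i)u\big)[i].
\end{equation}

Let $V_z$ be the $V$-filtration of $\M_w$ along $z=0$. It is graded by the powers of $z$, since the vector field defining this grading lies in $V_z^0\D$. Moreover $zV_z^\lambda=V_z^{\lambda+1}$ for all $\lambda$, since $z$ acts bijectively. Hence there is an exhaustive, discrete filtration $V_w$ on $\M$ such that
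\begin{equation}\label{Vz}
V_z^\lambda\M_w=\bigoplus_i(V_w^{\lambda-i}\M)[i].
\end{equation}
By (\ref{open_part}), we also have
\begin{equation}\label{FVz}
F_kV_z^\lambda\M_w=\bigoplus_i(F_kV_w^{\lambda-i}\M)[i]\quad\text{for}\quad\lambda>0.
\end{equation}

The operators of degree $0$ in $V_z^1\D$ act on $\M[0]$ as the elements of $V_w^1\D_Y$. Therefore (\ref{criterion}) holds for $V_w$, with $\theta_w$ and $V_w^1\D_Y$ in place of $\theta$ and $V^1\D_Y$. It follows that $V_w$ is the usual $V$-filtration when all weights are $0$ or $1$, and that $V_{Nw}^\lambda=V_w^{\lambda/N}$ for every integer $N\geq 1$.

Finally, (\ref{Vz}) and (\ref{FVz}) show that
$$\Sp_w\M:=\psi_z\M_w=\bigoplus_{\lambda\in\QQ}\gr_{V_w}^\lambda\M,$$
with the filtration induced by $F$, is a Hodge module on $(z=0)$. The operators $\tilde y_i$ and $\partial_{\tilde y_i}$ act on it as the symbols of $y_i$ and $\partial_{y_i}$, and we drop the tildes when referring to this action.

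\subsection{A lifting theorem for nearby cycles}
The next statement is a version, for arbitrary Hodge modules, of the restriction theorems in \cite{MP2} and \cite{SY}; see also \cite{Chen} for inversion of adjunction. The idea is that when the weights are large, $F_kV^\beta$ is a graded piece of the Hodge filtration of $\M_w$. This allows us to use the functoriality of the Hodge filtration.

\begin{theorem}\label{lifting}
Let $\K$ be a Hodge module on $S\times\AAA^c$, and let $\tau$ be one of a system of coordinates on $S$. Denote by $W$ the $V$-filtration along $\tau=0$, and by $V$ the $V$-filtration along $t=0$, where $t_1,\ldots,t_c$ are the coordinates on $\AAA^c$. If $0<\lambda\leq1$ and $\beta\in\RR$, then every
$$\bar u\in F_kV^\beta(\gr_W^\lambda\K)$$
is the class of an element of $F_k\K\cap V^\beta\K\cap W^\lambda\K$.
\end{theorem}

Here $V^\beta(\gr_W^\lambda\K)$ refers to the $V$-filtration of the $\D$-module $\gr_W^\lambda\K$, which in general differs from the filtration induced by $V^\bullet\K$.

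\begin{proof}
As $V^\bullet\K$ is discrete and left continuous, we can choose integers $m\geq1$ and $j<m\beta$ such that $V^{(j-k)/m}\K=V^\beta\K$. Let $w$ give weight $0$ to the coordinates on $S$ and weight $m$ to the $t_i$. We apply \S\ref{weighted} to both $\K$ and $\N=\psi_\tau\K$.

Nearby cycles commute with smooth pull-back, so the restriction of $\psi_\tau(\K_w)$ to $(z\neq0)$ is $p^*\N$. By adjunction, we obtain a morphism of mixed Hodge modules
$$\phi\colon\iota_!\,p^*\N\longrightarrow\psi_\tau(\K_w)$$
which is the identity on $(z\neq0)$. Since $m\beta-j>0$, formula (\ref{FVz}) gives $\bar u[-j]\in F_kV_z^{>0}\N_w$. By (\ref{open_part}), we may view it as an element of $F_k(\iota_!\,p^*\N)$. The component of $\phi(\bar u[-j])$ in $\gr_W^\lambda\K_w$ is thus the class of some
$$v=\sum_iu_i[i]\in F_k\K_w\cap W^\lambda\K_w.$$

Restricting to $(z\neq0)=S\times\AAA^c\times\mathbf{G}_m$, we see that every $u_i$ lies in $F_k\K\cap W^\lambda\K$, and that the class of $u_{-j}$ is $\bar u$. On the other hand, $v\in V_z^{-k}\K_w$ by Lemma~\ref{CD}~ii). By (\ref{Vz}), this gives
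$$u_{-j}\in V_w^{j-k}\K=V^{(j-k)/m}\K=V^\beta\K.\qedhere$$
\end{proof}

\subsection{Comparison with a weighted filtration}\label{setup}
From now on $X$ is affine, with coordinates $x_1,\ldots,x_n$ that generate the ideal $\m$ of the point $x$. We put $Y=X\times\AAA^c$ and $\theta=\sum_i\partial_{t_i}t_i$, and we reserve the letter $V$ for $V$-filtrations along $t=0$.

Fix $N\geq1$. Give the $x_i$ weight $1$ and the $t_i$ weight $N$, and denote the corresponding objects by $I_N^j$, $V_N$ and $\Sp_N$. The Euler operator is
$$\theta_N=\sum_i\partial_{x_i}x_i+N\theta.$$
Let $\M$ be any Hodge module on $Y$. Then
$$\N=\Sp_N\M=\bigoplus_\ell\N_\ell,\qquad\N_\ell=\gr_{V_N}^\ell\M,$$
is a Hodge module on $\AAA^n\times\AAA^c$. The summand $\N_\ell$ is a generalized eigenspace of $\theta_N$. Since $\theta_N$ preserves $V^\bullet\N$, both $V^\bullet\N$ and $F_\bullet\N$ are compatible with this decomposition.

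\begin{lemma}\label{inclusion}
For every $\beta\in\RR$, we have $F_kV^\beta\M\subseteq V_N^{N\beta-k-1}\M$.
\end{lemma}

\begin{proof}
Let $u\in F_kV^\beta\M$, and let $j$ be the integer with $N\beta-1\leq j<N\beta$. Let $w$ give weight $0$ to the $x_i$ and weight $N$ to the $t_i$. By (\ref{FVz}), we have $u[-j]\in F_k\M_w$.

We apply Lemma~\ref{CD}~ii) and (\ref{criterion}) along the subvariety $(x_1=\cdots=x_n=z=0)$ of $Y_w$. By (\ref{euler}), its Euler operator acts on $\M[-j]$ as $\theta_N-j$. We obtain a nonzero polynomial $b$, with roots in $[-k,\infty)$, such that
$$\big(b(\theta_N-j)u\big)[-j]=P\cdot u[-j],$$
where $P$ is a sum of operators
$$h\,\partial_x^a\,\tilde t^{\mu}\partial_{\tilde t}^{\nu}\,z^i\partial_z^{i'},\qquad h\in\m^e,\quad e-|a|+i-i'\geq1.$$
We may keep only the terms of degree $0$, that is, those with $i-i'=N(|\mu|-|\nu|)$. Such a term acts on $\M[-j]$ as $h\,\partial_x^at^\mu\partial_t^\nu$ times a polynomial in $\theta$, and this operator lies in $V_N^1\D_Y$. By (\ref{criterion}) for $V_N$, we conclude that $u\in V_N^{j-k}\M$.
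\end{proof}

\begin{lemma}\label{skoda}
If $\ell-N\gamma\geq n+r$, then
$$F_kV^\gamma\N_\ell\subseteq F_kV^{>\gamma}\N_\ell+\sum_{|a|=r}x^a\cdot F_k\N_{\ell-r}.$$
\end{lemma}

\begin{proof}
The specialization of $\N$ along $t=0$ is the Hodge module
$$\cP=\bigoplus_{\gamma,\ell}\cP_{\gamma,\ell},\qquad\cP_{\gamma,\ell}=\gr_V^\gamma\N_\ell,$$
whose Hodge filtration is bigraded. The operator $\sum_i\partial_{x_i}x_i=\theta_N-N\theta$ has the single eigenvalue $\ell-N\gamma$ on $\cP_{\gamma,\ell}$. By (\ref{criterion}), this summand lies in the piece of index $\ell-N\gamma$ of the $V$-filtration of $\cP$ along $(x_1=\cdots=x_n=0)$. Applying Lemma~\ref{CD}~i) $r$ times and taking homogeneous components, we obtain
$$F_k\cP_{\gamma,\ell}=\sum_{|a|=r}x^a\cdot F_k\cP_{\gamma,\ell-r},$$
which implies the assertion.
\end{proof}

\begin{proposition}\label{comparison}
Suppose that
\begin{equation}\label{gap}
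\gr_V^\gamma\Sp_N\M=0\quad\text{for}\quad\beta-\frac{n+k+r+2}{N}<\gamma<\beta.
\end{equation}
Then the three modules
$$F_kV^\beta\M\ \subseteq\ F_kV^{\beta-1/N}\M\ \subseteq\ F_kV_N^{N\beta-k-2}\M$$
have the same image in $F_k\M/\m^rF_k\M$.
\end{proposition}

\begin{proof}
The second inclusion is Lemma~\ref{inclusion}. Put $A=F_kV^\beta\M+\m^rF_k\M$. We have to show that $F_kV_N^\ell\M\subseteq A$ for all $\ell\geq N\beta-k-2$.

We first check this for $\ell\gg0$. The module in (\ref{FVz}), with $\lambda=1$, is finitely generated over $\bigoplus_jI_N^jz^{-j}$. Hence there is $C$ such that $F_kV_N^j\M\subseteq I_N^{j-C}F_k\M$ for all integers $j$. For any given $e$, we have $I_N^{j-C}\subseteq\m^r\shO_Y+(t_1,\ldots,t_c)^e$ when $j\gg0$. Since $F_k\M\subseteq V^{-k}\M$, we also have $(t_1,\ldots,t_c)^eF_k\M\subseteq F_kV^\beta\M$ when $e\geq\beta+k$. This proves the claim.

As $V_N$ is discrete, it remains to show that
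\begin{equation}\label{step}
F_kV_N^\ell\M\subseteq A+F_kV_N^{>\ell}\M\quad\text{for}\quad\ell\geq N\beta-k-2.
\end{equation}
By (\ref{gap}), every jump $\gamma<\beta$ of $V^\bullet\N$ satisfies $\ell-N\gamma\geq n+r$. Applying Lemma~\ref{skoda} successively at the finitely many jumps in $[-k,\beta)$, we get
$$F_k\N_\ell=F_kV^\beta\N_\ell+\sum_{|a|=r}x^a\cdot F_k\N_{\ell-r}.$$
The elements of the second summand lift to $\m^rF_k\M\cap V_N^\ell\M$, by the definition of $F_\bullet\N$.

Now let $\bar u\in F_kV^\beta\N_\ell$. Write $\N=\psi_\tau\K$, where $\K=\M[\tau,\tau^{-1}]$ is the module of \S\ref{weighted} for the present weights, and $\tau$ denotes the deformation parameter. Choose $i\in\ZZ$ with $0<\ell+i\leq1$. By Theorem~\ref{lifting}, $\bar u[i]$ is the class of an element
$$\sum_{i'}u_{i'}[i']\in F_k\K\cap V^\beta\K\cap W^{\ell+i}\K.$$
By (\ref{FVz}), the element $u_i$ lies in $F_kV_N^\ell\M$, and its class is $\bar u$. On $(\tau\neq0)$, the subvariety $(\tilde t=0)$ is $(t=0)\times\mathbf{G}_m$, so we also have $u_i\in V^\beta\M$.

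Thus every element of $F_k\N_\ell$ lifts to $A\cap V_N^\ell\M$, which gives (\ref{step}).
\end{proof}

\section{The proof of finite determinacy}

We now prove Theorem~\ref{thmB}, keeping the notation of \S\ref{setup}. Shrinking $X$ around $x$ does not change $\Lambda_k/\m^r\Lambda_k$, so we may always assume that the germs under consideration are regular on $X$.

\subsection{Changing the functions}
The $\D_Y$-module structure of $M_f$ is given by the obvious actions of $\shO_X$ and the $\partial_{t_i}$, together with
\begin{equation}\label{action}
\begin{aligned}
t_i\cdot u\partial_t^a&=f_iu\,\partial_t^a-a_iu\,\partial_t^{a-\mathbf 1_i},\\
\partial_{x_j}\cdot u\partial_t^a&=(\partial_{x_j}u)\,\partial_t^a-\sum_i\frac{\partial f_i}{\partial x_j}u\,\partial_t^{a+\mathbf 1_i},
\end{aligned}
\end{equation}
where $\mathbf 1_1,\ldots,\mathbf 1_c$ is the standard basis of $\ZZ^c$.

\begin{lemma}\label{jets}
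If $f\equiv g\bmod\m^{N+1}$, then $V_N^\ell M_f=V_N^\ell M_g$ for all $\ell$, and $\Sp_NM_f=\Sp_NM_g$ as filtered $\D$-modules.
\end{lemma}

\begin{proof}
Put $h=g-f$. Let $\sigma$ be the automorphism of $\D_Y$ that fixes $\shO_X$ and the $\partial_{t_i}$, and satisfies
$$\sigma(t_i)=t_i+h_i,\qquad\sigma(\partial_{x_j})=\partial_{x_j}-\sum_i\frac{\partial h_i}{\partial x_j}\partial_{t_i}.$$
By (\ref{action}), an operator $P$ acts on $M_g$ as $\sigma(P)$ acts on $M_f$. In both formulas, the added term has larger weight than the original one. Thus $\sigma$ and its inverse preserve $V_N^\bullet\D_Y$ and induce the identity on the associated graded ring. The first assertion now follows from (\ref{criterion}) for $V_N$, and the second follows from the first.
\end{proof}

\subsection{Approximate functional equations}
Fix generators $e_1,\ldots,e_s$ of $M$ over $\D_X$. They also generate $M_f$ over $\D_Y$. We put
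$$U^j=\sum_iV_N^j\D_Y\cdot e_i\subseteq M_f.$$
For $d\geq1$, let $\Gamma_d$ be the union of the groups $\frac1m\ZZ$ with $\varphi(m)\leq d$, where $\varphi$ is Euler's function. This is a finite union.

\begin{lemma}\label{eigenvalues}
Let $b$ be a nonzero polynomial of degree at most $d$ such that $b(\theta)e_i\in U^1$ for all $i$. If $\gr_V^\gamma\Sp_NM_f\neq0$, then $\gamma$ is congruent modulo $\ZZ$ to a root of $b$, and $\gamma\in\Gamma_d$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of integer translates of the roots of $b$. If $Q=h\,\partial_x^at^\mu\partial_t^\nu$ lies in $V_N^j\D_Y$, with $h\in\shO_X$, then
$$b(\theta-|\mu|+|\nu|)\,Qe_i=Q\,b(\theta)e_i\in U^{j+1}.$$
Hence every element of $U^j$ is sent into $U^{j+1}$ by a polynomial in $\theta$ with roots in $\Sigma$. We have $U^j\subseteq V_N^{j-C}M_f$ for some constant $C$. By iteration, every element of $\Sp_NM_f$ is thus killed by a polynomial in $\theta$ with roots in $\Sigma$. Since $\theta-\gamma$ is nilpotent on $\gr_V^\gamma$, the first assertion follows.

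Consider now the specialization $\bigoplus_\gamma\gr_V^\gamma\Sp_NM_f$, which is a module of nearby cycles. The eigenvalues of its monodromy are the numbers $\exp(-2\pi\sqrt{-1}\gamma)$, where $\gamma$ runs over the jumps. We have just seen that there are at most $d$ of them. They are roots of unity, and they form a Galois-stable set since the monodromy is defined over $\QQ$. If one of them has order $m$, we therefore have $\varphi(m)\leq d$.
\end{proof}

The second assertion involves only the degree of $b$. We will thus not need any information about the roots of the polynomials constructed next.

\subsection{Formal power series}
Let $\widehat\shO=\CC[[x_1,\ldots,x_n]]$ and $\widehat M=\widehat\shO\otimes_{\shO_X}M$. For every $f\in\widehat\shO^{\oplus c}$, the formulas (\ref{action}) define a module $\widehat M_f$. We say that $P$ is an \emph{operator of size $d$} if it is an $\widehat\shO$-linear combination of the monomials
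$$\partial_x^at^\mu\partial_t^\nu\quad\text{with}\quad|\mu|>|\nu|\quad\text{and}\quad|a|+|\mu|+|\nu|\leq d.$$

\begin{lemma}\label{formal}
For every $f\in\widehat\shO^{\oplus c}$, there are an integer $d\geq 1$, a nonzero polynomial $b$ of degree at most $d$, and operators $P_i$ of size $d$, such that $b(\theta)e_i=P_ie_i$ in $\widehat M_f$ for all $i$.
\end{lemma}

\begin{proof}
We can multiply such an equation by any polynomial in $\theta$, at the cost of increasing $d$. It is therefore enough to treat one element $e\in M$. Following \cite{Mustata}, we reduce to the case of one function by considering
$$G=\sum_iy_if_i\in R:=\CC[[x_1,\ldots,x_n,y_1,\ldots,y_c]].$$

The $\D_R$-module $M_R=R\otimes_{\shO_X}M\subseteq\widehat M[[y]]$ is holonomic. Every element of a holonomic module over a formal power series ring satisfies a Bernstein--Sato equation with respect to every element of the ring; see \cite[Chapter~3, \S3]{Bjork} and \cite[\S3.1]{MN}. That is, there are $b_0\neq0$ and $Q(s)=\sum_lQ_ls^l\in\D_R[s]$ such that
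$$b_0(s)G^se=Q(s)G^{s+1}e\quad\text{in}\quad M_R[G^{-1},s]G^s.$$
The Leibniz rule expresses the difference of the two sides as $v(s)G^{s-m}$, for some $m\geq 0$ and some $v(s)\in M_R[s]$. The coefficients of $v$ are killed by a power of $G$. Hence
\begin{equation}\label{integers}
b_0(j)G^je=Q(j)G^{j+1}e\quad\text{in}\quad M_R
\end{equation}
for all integers $j\gg0$. (If $G=0$, this holds with $b_0=1$ and $Q=0$.) After multiplying $b_0$ and $Q$ by finitely many factors $s-j$, we may assume that (\ref{integers}) holds for all $j\geq0$.

Since $G$ is linear in $y$, we may replace each $Q_l$ by its homogeneous part of degree $-1$ in $y$. This part is polynomial in $y$ and $\partial_y$, because $Q_l$ has finite order. Dividing (\ref{integers}) by $j!$ and summing over $j$, we obtain in $\widehat M[[y]]$ the identity
$$b_0(\vartheta)\exp(G)e=\sum_lQ_l\,(\vartheta-1)^l\,\vartheta\,\exp(G)e,\qquad\vartheta=\sum_iy_i\partial_{y_i}.$$

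By (\ref{action}), the map $u\partial_t^a\mapsto(-y)^a\exp(G)u$ embeds $\widehat M_f$ in $\widehat M[[y]]$. It is compatible with $\widehat\shO$ and the $\partial_{x_j}$, and it takes $t_i$, $\partial_{t_i}$, $\theta$ to $\partial_{y_i}$, $-y_i$, $-\vartheta$ respectively. The identity above thus reads $b_0(-\theta)e=Pe$, where $P$ is a finite $\widehat\shO$-linear combination of monomials $\partial_x^at^\mu\partial_t^\nu$ with $|\mu|-|\nu|=1$.
\end{proof}

A subset of $\widehat\shO^{\oplus c}$ is a \emph{cylinder} if it is defined by a constructible condition on finitely many Taylor coefficients. The following fact is familiar from motivic integration; compare \cite[Lemma~2.4]{DL}.

\begin{lemma}\label{compact}
Every countable cover of $\widehat\shO^{\oplus c}$ by cylinders has a finite subcover.
\end{lemma}

\begin{proof}
The cylinders are all defined over a countable subfield $K\subset\CC$. They come from constructible subsets of $T=\operatorname{Spec}K[a_1,a_2,\ldots]$, where the $a_i$ stand for the Taylor coefficients. Every residue field of $T$ is countable, hence embeds in $\CC$ over $K$. These constructible subsets therefore cover $T$, which is compact in the constructible topology.
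\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}
For every $d\geq1$, choose an integer $N_d>d$ so large that
$$\Gamma_d\cap\Big(\beta-\frac{n+k+r+2}{N_d},\ \beta\Big)=\emptyset,$$
and put $L_d=dN_d+1$. Consider the finitely generated $\shO_X$-module
$$H_d=\sum_i\sum_{|a|+|\nu|\leq d}\shO_X\,(\partial_x^ae_i)\,\partial_t^\nu\ \subseteq\ \bigoplus_\nu M\,\partial_t^\nu,$$
and let $\widehat H_d=\widehat\shO\otimes_{\shO_X}H_d$. It does not depend on $f$, and (\ref{action}) shows that $H_d=\sum_iF_d\D_Y\cdot e_i$ in every $M_f$.

Let $Z_d$ be the set of those $f\in\widehat\shO^{\oplus c}$ for which there are a nonzero polynomial $b$ of degree at most $d$ and operators $P_i$ of size $d$ such that
\begin{equation}\label{approximate}
\big(b(\theta)-P_i\big)e_i\in\m^{L_d}\widehat H_d\quad\text{in $\widehat M_f$, for all $i$.}
\end{equation}
Here we may take the coefficients of the $P_i$ to be polynomials of degree less than $L_d$. The class of the left-hand side in the finite-dimensional vector space $H_d/\m^{L_d}H_d$ is a polynomial function of $b$, of the $P_i$, and of the Taylor coefficients of $f$ of degree less than $L_d+d$. By Chevalley's theorem, $Z_d$ is a cylinder.

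The $Z_d$ cover $\widehat\shO^{\oplus c}$ by Lemma~\ref{formal}. By Lemma~\ref{compact}, there is $d_0$ such that $Z_1,\ldots,Z_{d_0}$ already cover it. We claim that
$$q=1+\max\{N_1,\ldots,N_{d_0}\}$$
has the required property.

Indeed, let $f\equiv g\bmod\m^q$ be regular on $X$. Choose $d\leq d_0$ with $f\in Z_d$, and put $N=N_d$. Since the $P_i$ have polynomial coefficients, (\ref{approximate}) gives $(b(\theta)-P_i)e_i\in\m^{L_d}H_d$ in $M_f$. We have
$$P_i\in V_N^{N-d}\D_Y\subseteq V_N^1\D_Y\qquad\text{and}\qquad\m^{L_d}H_d\subseteq U^{L_d-dN}=U^1,$$
so $b(\theta)e_i\in U^1$ for all $i$. By Lemma~\ref{eigenvalues} and the choice of $N_d$, condition (\ref{gap}) holds for $M_f$. By Lemma~\ref{jets}, it holds for $M_g$ as well, and
$$F_kV_N^{N\beta-k-2}M_f=F_kV_N^{N\beta-k-2}M_g.$$
For $\beta-\frac1q\leq\gamma\leq\beta$, Proposition~\ref{comparison} shows that both $F_kV^\gamma M_f$ and $F_kV^\beta M_g$ agree with this module modulo $\m^r\Lambda_k$. This proves the claim.

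If $M=\shO_X$, we take the single generator $e_1=1$. The sets $Z_d$, and hence $q$, then depend only on $n$, $c$, $k$, $r$ and $\beta$. \qed

\section{Application to Hodge ideals and the spectrum}

In this section $M=\shO_X$, and we write $B_f$ for $M_f$.

\subsection{Proof of Theorem~\ref{thmA}}
Let $q\geq r$ be given by Theorem~\ref{thmB} for $c=1$ and $\beta=1$. The assertion is trivial away from the point $x$ defined by $\m$. In the local ring $\shO_X/\m^q$, two generators of the same principal ideal differ by a unit. We can thus choose local equations $f$ of $D$ and $g$ of $E$ with $f\equiv g\bmod\m^q$.

By \cite[Theorem~A$'$]{MP3}, the ideal $I_k(D)$ is the image of $F_kV^1B_f$ under the $\shO_X$-linear map
$$\Lambda_k\longrightarrow\shO_X,\qquad\sum_{j=0}^kv_j\partial_t^j\longmapsto\sum_{j=0}^kj!\,f^{k-j}v_j,$$
and similarly for $E$. The maps for $f$ and $g$ agree modulo $\m^r$. The modules $F_kV^1B_f$ and $F_kV^1B_g$ agree modulo $\m^r\Lambda_k$ by Theorem~\ref{thmB}. Hence $I_k(D)+\m^r=I_k(E)+\m^r$. \qed

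\begin{remark}
The same proof applies to the ideals $I_k(\alpha D)$ for a fixed $\alpha\in\QQ_{>0}$, with $q$ depending also on $\alpha$. One takes $\beta=\alpha$ and replaces $j!$ by $\alpha(\alpha+1)\cdots(\alpha+j-1)$, as in \emph{loc.~cit.}
\end{remark}

\begin{remark}\label{rmk_MOP}
It follows that \cite[Conjecture~11.1]{MOP} holds with the constant $q(n,k,r)$, independent of $D$. We may assume that $n\geq2$, since Hodge ideals are trivial on curves. Suppose that $g\equiv af\bmod\m^q$. After adding to $a$ a general element of $\m^q$, we may assume that the divisor $D'$ of $af$ is reduced near $x$. Theorem~\ref{thmA} gives $I_k(E)\subseteq I_k(D')+\m^r$, and $I_k(D')\subseteq I_k(D)$ by subadditivity \cite[Theorem~B]{MP2}.
\end{remark}

\begin{remark}\label{rmk_explicit}
For a fixed $D$ through $x$, the argument gives an explicit order. Suppose that $b_f(s)f^s=P(s)f^{s+1}$ near $x$, where $P(s)$ has order $e$ in the $\partial_{x_i}$. Let $\eta$ be the least positive number congruent modulo $\ZZ$ to a root of $b_f$. If $N>e$, then $b_f(-\theta)\cdot1=P(-\theta)t\cdot1\in U^1$. If moreover $N\geq(n+k+r+2)/\eta$, then the first assertion of Lemma~\ref{eigenvalues} gives (\ref{gap}) for $\beta=1$. The conclusion of Theorem~\ref{thmA} thus holds for this $D$, and all $E$, with $q=N+1$.
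\end{remark}

\subsection{Du Bois singularities and spectral numbers}

\begin{proof}[Proof of Corollary~\ref{corC}]
Let $Z$ be defined at $x$ by the regular sequence $f=(f_1,\ldots,f_c)$. By \cite{CDMO} and \cite{MP4}, $Z$ is $k$-Du Bois at $x$ if and only if $F_kB_f\subseteq V^cB_f$ near $x$. By Nakayama's lemma, this is equivalent to
$$F_kV^cB_f+\m\Lambda_k=\Lambda_k.$$
It is now enough to apply Theorem~\ref{thmB} with $r=1$ and $\beta=c$, for each $c\leq n$.
\end{proof}

For $c=1$, recall Saito's microlocal $V$-filtration on $\shO_{X,x}$. For $k\geq0$ and $0<\alpha\leq1$, the ideal $\widetilde V_f^{k+\alpha}$ consists of the coefficients of $\partial_t^k$ in the elements of $F_kV^\alpha B_f$. The minimal exponent of $f$ at $x$ is at least $\beta$ if and only if $\widetilde V_f^\beta$ is the unit ideal; see \cite{Saito-MLCT} and \cite{MP3}. Suppose that $f$ has an isolated singularity, with Jacobian ideal $J_f$. Then the colength of $J_f+\widetilde V_f^\beta$ is the number of spectral numbers of $f$ that are less than $\beta$, where the spectrum is normalized to lie in $(0,n)$; see \cite[\S1]{JKSY}.

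\begin{proof}[Proof of Corollary~\ref{corD}]
Both sets are contained in $(0,n)$. It is therefore enough to show that every $\beta>0$ is the right endpoint of an interval $[\beta-\epsilon,\beta)$ that meets neither of them. Write $\beta=k+\alpha$ with $0<\alpha\leq1$. Theorem~\ref{thmB}, applied with $g=f$, gives $\epsilon\in(0,\alpha)$ such that
\begin{equation}\label{no_jump}
\widetilde V_f^{\beta-\epsilon}+\m^i=\widetilde V_f^{\beta}+\m^i\quad\text{for all}\quad f.
\end{equation}
If $\widetilde V_f^{\beta-\epsilon}$ is the unit ideal, then so is $\widetilde V_f^\beta$. Hence no minimal exponent lies in $[\beta-\epsilon,\beta)$.

Suppose now that the $i^{\rm th}$ spectral number of $f$ lies in this interval. Then $J_f+\widetilde V_f^{\beta-\epsilon}$ has colength less than $i$, while $J_f+\widetilde V_f^\beta$ has colength at least $i$. By Nakayama's lemma, $J_f+\widetilde V_f^\beta+\m^i$ still has colength at least $i$. This contradicts (\ref{no_jump}).
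\end{proof}

\subsection{Examples}
We end by showing that two features of the statements above are necessary.

\begin{example}
Theorem~\ref{thmB} fails if $V^\beta$ is replaced by $V^{>\beta}$, even for a fixed $f$. On $\AAA^3$, take $f=x_1x_2$ and $g=x_1x_2+x_3^m$, with $m\geq 2$. Their minimal exponents are $1$ and $1+\frac1m$. Hence $\partial_t$ lies in $F_1V^{>0}B_g$ for every $m$, but not in $F_1V^{>0}B_f+\m\Lambda_1$. The same example shows that Corollary~\ref{corC} has no analogue for rational singularities.
\end{example}

\begin{example}
The constant in Theorem~\ref{thmA} grows at least doubly exponentially with $n$. Let $s_1=2$ and $s_{i+1}=s_1\cdots s_i+1$ be Sylvester's sequence, so that $\sum_{i<n}\frac1{s_i}=1-\frac1{s_n-1}$. For $n\geq3$, let $D$ and $E$ be defined by
$$f=x_1^{s_1}+\cdots+x_{n-1}^{s_{n-1}}\qquad\text{and}\qquad g=f+x_n^{s_n-1}.$$
The pair $(\AAA^n,E)$ is log canonical at the origin, while $(\AAA^n,D)$ is not. Thus $I_0(E)$ is trivial at the origin and $I_0(D)\subseteq\m$. Since $f\equiv g\bmod\m^{s_n-1}$, we obtain $q(n,0,1)\geq s_n$.
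\end{example}

\end{document}
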